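\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\dv}{\operatorname{div}}

\title{Relative K-stability does not imply K-polystability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In each dimension at least four we construct a polarised manifold with
vanishing Futaki invariant which is K-stable relative to a maximal torus,
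but is not K-polystable. Sz\'ekelyhidi's criterion for extremal metrics can
therefore miss an obstruction coming from a smooth algebraic degeneration.
The construction disproves the conjecture of Codogni and Stoppa on
equivariant K-polystability for every non-trivial reductive group.
\end{abstract}

\section{Introduction} \label{sec:intr}

Sz\'ekelyhidi~\cite{Sz07} conjectured that a polarised manifold carries an
extremal K\"ahler metric exactly when it is K-stable relative to a maximal
torus $T$ of automorphisms. This condition involves only the
test-configurations which commute with $T$. It is modelled on his theorem
that, in finite dimensions, the orbits of critical points of the norm squared
of a moment map are detected by the one-parameter subgroups commuting with a
maximal torus of the stabiliser. The theorem has an analytic part, that
stability produces a critical point, and an algebraic part, that nothing is
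lost by testing only symmetric degenerations.

For manifolds the analytic part is now fairly well understood. Stoppa and
Sz\'ekelyhidi~\cite{SS11} proved that an extremal metric implies relative
K-stability. The converse holds for stronger notions of stability (see
Boucksom-Jonsson~\cite{BJ25}, and Trusiani~\cite{Tr26} for constant scalar
curvature). On the other hand Liu~\cite{Liu26}, following an idea
of~\cite{ACGT08}, has given a K-polystable fivefold with no extremal metric.
In his example no test-configuration at all detects the obstruction.

The algebraic part has remained open. When the Futaki invariant vanishes, it
says that K-stability relative to $T$ implies K-polystability. Codogni and
Stoppa~\cite[Conjecture 1]{CS19} conjectured more generally that
K-polystability can be tested equivariantly for any reductive group of
automorphisms. This is true for anticanonically polarised Fano varieties, by
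Datar-Sz\'ekelyhidi~\cite{DS16} and Zhuang~\cite{Zh21}, and it is true in
Liu's example. For K-semistability the corresponding statement holds on every
polarised manifold, by Tian and Zhang~\cite{TZ26}. We show that the algebraic
part nevertheless fails.

\begin{thm}\label{thm:main}
For every $n\geqslant 4$ there is a smooth polarised variety of dimension $n$,
with connected automorphism group $\C^*$ and vanishing Futaki invariant, which
is K-stable relative to this maximal torus, but has a non-product
test-configuration with smooth central fibre and zero Futaki invariant. In
particular it is not K-polystable, and it has no extremal metric in the class
of the polarisation.
\end{thm}

By~\cite{TZ26} the invariant of this test-configuration could not be negative.
The failure is not special to tori.

\begin{thm}\label{thm:groups}
{\rm (a)} Every non-trivial reductive group $G$, connected or not, acts
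faithfully on a smooth polarised variety which is $G$-equivariantly
K-polystable but not K-polystable.

{\rm (b)} For every $n\geqslant 3$ there is a smooth K-stable polarised variety
of dimension $n$ with an \'etale double cover which is not K-polystable.
\end{thm}

We do not know whether Theorem~\ref{thm:main} has an analogue in dimension two
or three.

After recalling the definitions in the next section, we describe in
section~\ref{sec:sym} a finite dimensional model, together with a way of making
filtrations symmetric. The examples, which are blowups of the product of a
curve and a quadric, are introduced in section~\ref{sec:ex}. We prove that they
are K-semistable in section~\ref{sec:semi}, study the case of equality in
section~\ref{sec:eq}, and deduce the theorems in section~\ref{sec:proof}.

\section{Basic definitions} \label{sec:defn}

The facts recalled here can be found in Boucksom-Hisamoto-Jonsson
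\cite[sections 2, 3 and 7]{BHJ17}. Let $X$ be a smooth projective variety of
dimension $n$ with an ample $\mathbf{Q}$-divisor $L$, and put $R_k=H^0(X,kL)$
and $R=\bigoplus R_k$. Throughout, $k$ runs over the multiples of a
sufficiently large and divisible integer.

A decreasing filtration $(\cF^\lambda)_{\lambda\in\mathbf{R}}$ of a finite
dimensional vector space gives each non-zero vector $s$ a \emph{weight}, the
largest $\lambda$ with $s\in\cF^\lambda$. A basis is \emph{adapted} if each
$\cF^\lambda$ is spanned by part of it, and the \emph{total weight} is the sum
of the weights of such a basis. If the weights are non-negative this is
$\int_0^\infty\dim\cF^\lambda\,d\lambda$. Any two filtrations have a common
adapted basis. A filtration of the pieces of a graded algebra is
\emph{multiplicative} if $\cF^\lambda\cF^\mu\subset\cF^{\lambda+\mu}$.

A \emph{test-configuration} $(\cX,\cL)$ is a $\C^*$-equivariant flat polarised
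family over $\C$ with fibre $(X,L)$ over $1$. It determines a multiplicative
filtration with integer weights: $s\in\cF^\lambda R_k$ if $t^{-\lambda}s$
extends over $\cX$. The test-configurations correspond in this way to the
finitely generated filtrations, and $\mathrm{gr}_\cF R$ is the section ring of
the central fibre $\cX_0$. The \emph{product configurations} are those whose
filtration is given by the weights of a $\C^*$-action on $R$. Write the
dimension and the total weight of $R_k$ as
\[ d_k=c_0k^n+c_1k^{n-1}+O(k^{n-2}),\qquad
   w_k=a_0k^{n+1}+a_1k^n+O(k^{n-1}). \]
The \emph{Futaki invariant} of Donaldson~\cite{Don02} is
$F(\cX)=a_0c_1-a_1c_0$.

\begin{defn}
The pair $(X,L)$ is \emph{K-semistable} if $F(\cX)\geqslant0$ for all
test-con\-fi\-gu\-ra\-tions. If a group $G$ acts on $(X,L)$, then the pair is
\emph{$G$-equivariantly K-polystable} if $F(\cX)\geqslant0$ for all normal
$G$-equivariant test-configurations, with equality only for products. For
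trivial $G$ we say \emph{K-polystable}, and we say \emph{K-stable} if in
addition $X$ has no holomorphic vector fields.
\end{defn}

The restriction to normal total spaces is the standard one, and is necessary by
Li-Xu~\cite{LX14}. If $F$ vanishes on the $\C^*$-actions in a maximal torus $T$,
then the extremal vector field is zero. In that case K-stability relative to
$T$, in the sense of~\cite{Sz07}, is the same as $T$-equivariant
K-polystability.

Let $\overline{\cX}\to\PP^1$ be the compactification which is trivial at
infinity. Adding a multiple of a fibre to $\cL$ does not change $F$, so we
assume that $\cL$ is ample on $\overline\cX$. The weights on $R_k$ then lie in
an interval $[0,Ck]$, and
$H^0(\overline\cX,k\cL)=\bigoplus_{\lambda\geqslant0}t^{-\lambda}\cF^\lambda R_k$.
For normal $\cX$,
\begin{equation}\label{eq:inter} a_0=\frac{\cL^{n+1}}{(n+1)!},\qquad
 a_1=-\frac{K_{\overline\cX/\PP^1}\cdot\cL^n}{2\,n!}.
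\end{equation}
Normalising a test-configuration enlarges the filtration, preserves $a_0$ and
does not increase $F$. For normal $\cX$ and sufficiently divisible $d$, the
normalised base change $\cX^{(d)}$ by $t\mapsto t^d$ has reduced central fibre,
and $F(\cX^{(d)})\leqslant dF(\cX)$. Equality holds only if $\cX_0$ is reduced,
and then the base change simply multiplies the weights by $d$.

\section{Symmetry and stability} \label{sec:sym}

Let $V=\C^r$, $r\geqslant2$, with the quadratic form $q=z_1^2+\dots+z_r^2$, and
let $CO(V)=\C^*\cdot O(V)$ be its group of similarities. The first basis vector
$e_1$ is the sum of the isotropic vectors $v_\pm=(e_1\pm ie_2)/2$. Let
$\gamma(t)\in CO(V)$ act by $1$ on $v_+$, by $t^2$ on $v_-$, and by $t$ on
$e_3,\dots,e_r$. Then
\begin{equation}\label{eq:gamma}
 \lim_{t\to0}\gamma(t)e_1=v_+ ,
\end{equation}
so the orbit of $e_1$ is not closed in $V\setminus\{0\}$. When $r=3$, a maximal
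torus of the stabiliser of $e_1$ is $T=SO(2)$. A one-parameter subgroup
commuting with $T$ can only rescale $e_1$, so its limit, if it exists, is $e_1$
or $0$. Thus the symmetric degenerations detect the instability, as they must
by~\cite[section 3]{Sz07}, but they cease to do so once the origin is removed.

We will realise this picture by manifolds $X_v$, $v\in V$, with a divisor which
is ample for $v\neq0$, but not even semiample for $v=0$. The missing point still
gives a graded algebra with an action of $O(V)$, and we can use this symmetry
through the following result. Its proof is a version of Kempf's uniqueness
argument~\cite{Ke78}, with the geodesics between filtrations used
in~\cite{BLXZ23}.

\begin{prop}\label{prop:avg}
Let a group $G$ act on a graded algebra, not necessarily unital, with countably
many finite dimensional pieces. For any multiplicative filtration $\cF$ there is
a $G$-invariant multiplicative filtration $\cF'$ such that on each piece:
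\begin{enumerate}
\item the weights of $\cF'$ lie between the least and greatest weights of $\cF$;
\item the total weights of $\cF'$ and $\cF$ are equal;
\item on each $G$-invariant subspace the total weight of $\cF'$ is at least that
of $\cF$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal{C}$ be the set of multiplicative filtrations with these three
properties. It contains $\cF$ and is preserved by $G$. After choosing a
Hermitian inner product on each piece, a filtration is the same as a Hermitian
operator whose eigenvalues are the weights. The subspace $\cF^\lambda$ varies
continuously as long as $\lambda$ is not an eigenvalue. So multiplicativity is a
closed condition, and the total weight on a subspace is upper semicontinuous.
Hence $\mathcal{C}$ is compact in the product topology.

Define the midpoint of $\cF_0,\cF_1\in\mathcal{C}$ to be
$\lambda\mapsto\sum_{\mu}\cF_0^{\lambda+\mu}\cap\cF_1^{\lambda-\mu}$. It is
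multiplicative, and in a common adapted basis it averages the weights. Its
restriction to a subspace contains the midpoint of the restrictions. It
therefore lies in $\mathcal{C}$.

Take the sum of the squares of the weights on each piece, and add these numbers
with positive coefficients so small that the series converges uniformly on
$\mathcal{C}$. This function is continuous and $G$-invariant. It has a unique
minimum, since the midpoint of two distinct minima would give a smaller value.
The minimum is the required filtration.
\end{proof}

\section{Example} \label{sec:ex}

Let $Q\subset\PP^{r+1}$ be the quadric $z_0z_{r+1}=q(z)$. It contains
$V=\{z_0=1\}$ and the point $\infty=[0:\dots:0:1]$, whose stabiliser is
$CO(V)\ltimes V$. We regard $U_k=H^0(Q,\cO(k))$ as a space of polynomials on
$V$. Its part of degree $m$, for $0\leqslant m\leqslant 2k$, is
\[ U_{k,m}=\Sym^mV^*\quad(m\leqslant k),\qquad
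   U_{k,m}=q^{m-k}\,\Sym^{2k-m}V^*\quad(m\geqslant k). \]
In the coordinates $z/q$ at $\infty$, the sections in $U_{k,m}$ are homogeneous
of degree $2k-m$.

Fix a curve $B$ of genus $g\geqslant2$, and write $\kappa=2g-2$, $K=\C(B)$,
$n=r+1$ and $p_0=r^{-2}$. For a large integer $N$ put
\[ n_j=N\binom{3}{j-1}\Big(\frac{12}{j}\Big)^r\quad(j=1,2,3,4),\qquad
   \epsilon=\frac{p_0}{n_1+3n_3}. \]
The third difference of a quadratic polynomial is zero, and that of $j^{1-r}$ is
negative, so
\begin{equation}\label{eq:balance}
\begin{split}
 n_1+3^sn_3&=2^sn_2+4^sn_4\qquad(s=r,\,r+1,\,r+2),\\
 n_1+3n_3&>2n_2+4n_4 .
\end{split}
\end{equation}
Choose disjoint reduced divisors $D_j$ of degree $n_j$ on $B$, and a divisor $M$
of degree zero whose class is not torsion. Then $A=M+\epsilon D_1+3\epsilon D_3$
has degree $p_0$.

For $v\in V$, let $\pi:X_v\to B$ be the blowup of $B\times Q$ in the finite sets
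\[ D_1\times\{0\},\qquad D_3\times\{v\},\qquad (D_2\cup D_4)\times\{\infty\}. \]
Denote by $E_j$ the sum of the exceptional divisors over $D_j$, and set
\[ L=\pi^*A+\cO_Q(1)-\epsilon\sum_j jE_j . \]
The link between blowups and the stability of configurations of points is
familiar from Stoppa~\cite{St10}. Here the sizes are chosen so that, when $v=0$,
the restriction of $L$ to the strict transform of $B\times\{0\}$ is $M$. This
obstructs finite generation as in Zariski's example~\cite{Za62}. From now on
$v\neq0$.

For $x\in[0,2]$ put $x_1=x_3=x$ and $x_2=x_4=2-x$, and define
\[ D(x)=A-\sum_j(j\epsilon-x_j)_+D_j,\qquad p(x)=\deg D(x),\qquad
   D_{k,m}=kD(m/k). \]
The function $p$ is concave, vanishes at $0$, and is positive on $(0,2]$ by
(\ref{eq:balance}). Sections of $\pi_*(kL)$ are polynomials in $z$ with
coefficients in $K$. Expanding them around the blown up points, we see that the
filtration of $\pi_*(kL)$ by the degree in $z$ has quotients
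$\cO(D_{k,m})\otimes U_{k,m}$.

Let $D=D_1+D_3$. For $m\leqslant\epsilon k$ the subbundle of polynomials of
degree at most $m$ is $\Sym^m\cE\otimes\cO(kM)$, where $\cE(-D)$ is the sheaf of
affine functions on $V$, with coefficients in $\cO_B$, which vanish on
$D_1\times\{0\}$ and $D_3\times\{v\}$. We have
\begin{equation}\label{eq:ext}
\begin{gathered}
 0\to\cO\to\cE\to\cO(D)\otimes V^*\to0,\\
 H^0(\cE(-D))=\{\ell\in V^*\,|\,\ell(v)=0\}.
\end{gathered}
\end{equation}
In particular the extension does not split.

\begin{lem}\label{lem:ample}
The divisor $L$ is ample on $X_v$. There is an $m_0$ independent of $k$ such
that for $m>m_0$, the top degree parts of the elements of $R_k$ of degree $m$,
together with zero, form the whole space
\[ R'_{k,m}=H^0(B,D_{k,m})\otimes U_{k,m}. \]
\end{lem}

\begin{proof}
Every non-zero quotient sheaf of $\cO(D)\otimes V^*$ has positive degree. So a
non-zero quotient bundle of $\cE$ of non-positive degree would be the isomorphic
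image of $\cO$, and would split (\ref{eq:ext}). By Hartshorne's
criterion~\cite{Ha71}, $\cE$ is ample. The bundle $\pi_*(kL)$ is built by
extensions from $\Sym^{\epsilon k}\cE\otimes\cO(kM)$ and line bundles of positive
degree, so it is ample too. Since $4\epsilon<1$, $L$ is $\pi$-ample, and hence
ample.

For $m\geqslant m_0$ all quotients of $\Sym^m\cE\otimes\cO(kM)$ have slope
greater than $\kappa$, and also $\deg D_{k,m}\geqslant 2g$. So $H^1$ vanishes for
the subbundle of polynomials of degree at most $m$, whenever $m\geqslant m_0$.
This gives the second statement.
\end{proof}

The group $O(V)$ acts on the algebra $R'=\bigoplus_{k,\,m>m_0}R'_{k,m}$. By
taking top degree parts, the filtration $\cF$ of a test-configuration induces a
multiplicative filtration of $R'$. Such specialisations are also used
in~\cite{CS19,Liu26}. If $w_{k,m}$ is the total weight on $R'_{k,m}$, then
\begin{equation}\label{eq:spec}
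 d_k=\sum_m\dim R'_{k,m}+O(1),\qquad w_k=\sum_m w_{k,m}+O(k).
\end{equation}

\section{Semistability} \label{sec:semi}

In this section we bound the Futaki invariant by a linear functional on convex
functions, like that of Donaldson~\cite{Don02} for toric varieties.

Let $\cH_j$ be the space of harmonic polynomials of degree $j$ on $V$. These are
distinct irreducible representations of $O(V)$. Put $h(x)=\min(x,2-x)$, and let
$\Delta$ be the triangle $0\leqslant y\leqslant h(x)$. Then $U_k$ is the direct
sum of the spaces $q^{(m-j)/2}\cH_j$, where $u=(m,j)$ runs over the points of
$k\Delta$ in the lattice $m\equiv j\pmod 2$. We have
\[ \dim\cH_j=\frac{2}{(r-2)!}\Big(j^{r-2}+\frac{(r-2)^2}{2}j^{r-3}+\cdots\Big), \]
a polynomial in $j$, except that $\dim\cH_0=1$ when $r=2$. For smooth $f$, and
also for continuous piecewise polynomial functions of $x$ with rational
breakpoints, the trapezium rule gives
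\begin{equation}\label{eq:EM}
 \sum_u f(u/k)\dim\cH_j=k^r\mu_0(f)+\tfrac12k^{r-1}\mu_1(f)+O(k^{r-2}),
\end{equation}
where
\begin{eqnarray*}
 (r-2)!\,\mu_0(f)&=&\int_\Delta fy^{r-2}\,dx\,dy,\\
 (r-2)!\,\mu_1(f)&=&2\int_0^2f(x,h(x))\,h^{r-2}\,dx
                    +(r-2)^2\int_\Delta fy^{r-3}\,dx\,dy .
\end{eqnarray*}
The last term is omitted if $r=2$. With $y_0=(r-2)/r$, the divergence theorem
gives the following identity, of the type used by Zhou and Zhu~\cite{ZZ08}:
\begin{equation}\label{eq:div}
 \mu_1(f)=r^2\mu_0(f)+r\mu_0\big((x-1)f_x+(y-y_0)f_y\big).
\end{equation}
It holds for continuous $f$ with integrable gradient. Define
\[ \nu(f)=\mu_1(pf)+\sigma\mu_0(pf)-\kappa\mu_0(f), \]
with the constant $\sigma$ chosen so that $\nu(1)=0$. By Riemann-Roch and
(\ref{eq:spec}), $c_0=\mu_0(p)$ and $2c_1=-\sigma c_0$, so that
\begin{equation}\label{eq:fut}
 2F(\cX)/c_0=-\sigma a_0-2a_1 .
\end{equation}
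As $N\to\infty$ we have $\sigma\to\kappa/p_0-r^2>0$.

\begin{lem}\label{lem:convex}
Let $N$ be sufficiently large. If $f$ is continuous and convex on $\Delta$, and
non-decreasing in $y$, then $\nu(f)\geqslant0$. Equality holds if and only if $f$
is an affine function of $x$.
\end{lem}

\begin{proof}
The projections of $\mu_0,\mu_1$ to the $x$-axis are multiples of $h^{r-1}dx$ and
$h^{r-2}dx$. The contribution of $D_j$ to $\nu(x-1)$ is therefore $(-1)^jn_j$
times a fixed linear combination of $(j\epsilon)^s$ for $s=r,r+1,r+2$. The
remaining terms vanish by symmetry, so $\nu(x-1)=0$ by (\ref{eq:balance}).

Subtracting an affine function supporting $f(\cdot,0)$ at $x=1$, we can now
assume that $f\geqslant0$ and $f(1,0)=0$. The barycentre of $\mu_0$ is $(1,y_1)$
with $y_1=(r-1)/(r+1)$, so by convexity
\[ \mu_0(1)f(1,y_0)\leqslant\frac{y_0}{y_1}\mu_0(f)
   =\Big(1-\frac{2}{r(r-1)}\Big)\mu_0(f). \]
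Let $\omega=p/p_0$. Then $\omega=1$ where $h\geqslant4\epsilon$, and
$\omega\geqslant h/(4\epsilon)$ elsewhere. Since $f$ is non-decreasing in $y$,
\begin{equation}\label{eq:slice}
 \mu_0(\omega f/h)\leqslant\mu_1(\omega f).
\end{equation}
Fix a small $\delta>0$, take $N$ so large that $(4\epsilon)^\delta\leqslant\delta$,
and set $\zeta(x)=(h^\delta-(4\epsilon)^\delta)_+$. Then
\[ 0\leqslant\zeta\leqslant\omega,\qquad|\zeta'|\leqslant\delta\omega/h,\qquad
   1-\zeta\leqslant2\delta\omega/h . \]
Apply (\ref{eq:div}) to $\zeta f$, and use
$(x-1)f_x+(y-y_0)f_y\geqslant f-f(1,y_0)$. We get
\begin{eqnarray*}
 \mu_1(\omega f)&\geqslant&(r^2+r)\mu_0(\zeta f)-r\mu_0(1)f(1,y_0)
                 -r\mu_0(|\zeta'|f)\\
 &\geqslant&\Big(r^2+\frac2{r-1}\Big)\mu_0(f)-(2r^2+3r)\delta\,\mu_1(\omega f).
\end{eqnarray*}
For a suitable $\delta$, depending only on $r$, this gives
$\mu_1(\omega f)\geqslant(r^2+1/r)\mu_0(f)$. Finally
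$1-\omega\leqslant4\epsilon\omega/h$, so by (\ref{eq:slice})
\[ \nu(f)/p_0\geqslant(1-4\epsilon\sigma)\mu_1(\omega f)
   -(\kappa/p_0-\sigma)\mu_0(f)\geqslant\frac1{2r}\mu_0(f) \]
for all large $N$, independently of $f$.
\end{proof}

We fix $N$ such that the lemma holds and $\sigma>0$. The next proof uses convex
bodies associated to a filtration, in the manner of Boucksom-Chen~\cite{BC11} and
Witt Nystr\"om~\cite{WN12}.

\begin{prop}\label{prop:semi}
For $v\neq0$ the pair $(X_v,L)$ is K-semistable. If $F(\cX)=0$, then there is an
affine function $\Phi(x)\geqslant 0$ with $a_0=\mu_0(p\Phi)$, such that for every
subspace $I\subset H^0(B,D_{k,m})$ the total weight of
$I\otimes U_{k,m}\subset R'_{k,m}$ is at most $k\Phi(m/k)\dim(I\otimes U_{k,m})$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:avg} to $R'$ and $O(V)$. The invariant filtration has
the form $\bigoplus I^\lambda_{k,u}\otimes q^{(m-j)/2}\cH_j$, with
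$I^\lambda_{k,u}\subset H^0(B,D_{k,m})\subset K$. The powers of an isotropic
linear form are harmonic, and $q^j\in\cH_j\cdot\cH_j$, so
\begin{equation}\label{eq:mult}
 I^\lambda_{k,u}I^{\lambda'}_{k',u'}\subset I^{\lambda+\lambda'}_{k+k',u+u'},
 \qquad \big(I^\lambda_{k,(m,j)}\big)^2\subset I^{2\lambda}_{2k,(2m,0)} .
\end{equation}
For a non-zero finite dimensional $I\subset K$, let $\deg I$ be the degree of the
least divisor $Z$ with $I\subset H^0(B,Z)$. This is additive under products. The
closure of the set of points $(u,\lambda,t)/k$ with $\lambda\geqslant0$,
$I^\lambda_{k,u}\neq0$ and $0\leqslant t\leqslant\deg I^\lambda_{k,u}$ is therefore
a compact convex set. It has the form
\[ \Omega=\{(\xi,\lambda,t)\,|\,\xi\in\Delta,\ 0\leqslant\lambda\leqslant\Phi(\xi),\
   0\leqslant t\leqslant e(\xi,\lambda)\}, \]
where $e(\xi,\lambda)\leqslant e(\xi,0)=p(x)$. Let $\Psi(\xi)\leqslant p\Phi$ be the
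area of its fibre over $\xi$. The functions $\Phi$ and $\sqrt\Psi$ are concave,
the latter by the Brunn-Minkowski inequality. Being upper semicontinuous on a
polygon, they are continuous. By (\ref{eq:mult}) we have
$\Phi(x,0)\geqslant\Phi(x,y)$, so $\Phi$ is non-increasing in $y$.

We first show that $a_0\geqslant\mu_0(\Psi)$. Let $(\xi,\lambda,t)$ be interior to
$\Omega$, and let $k\to\infty$ with $u/k\to\xi$. For small $\delta>0$ we can fix
$I=I^{\lambda_0}_{k_0,u_0}$, with least divisor $Z$, such that
\[ (1-\delta)\lambda_0>k_0\lambda,\qquad(1-\delta)\deg I>k_0t,\qquad
   \xi=(1-\delta)u_0/k_0+\delta\xi' \]
with $\xi'$ interior to $\Delta$. Write $(k,u)=i(k_0,u_0)+(k',u')$, where
$i=\lfloor(1-\delta)k/k_0\rfloor$ and $u'=(m',j')$. Then $u'/k'\to\xi'$, and for
large $k$ the base-point-free pencil trick gives
\[ I^{k\lambda}_{k,u}\supset I^i\cdot H^0(B,D_{k',m'})=H^0(B,iZ+D_{k',m'}). \]
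So $\dim I^{k\lambda}_{k,u}\geqslant kt$, and the claim follows from Fatou's lemma.

In the other direction, Riemann-Roch gives
$\dim I^{k\lambda}_{k,u}\leqslant ke(u/k,\lambda)+1-g$ when $ke\geqslant2g$, and in
any case the dimension is at most $ke+1$. By concavity
$e\geqslant p(1-\lambda/\Phi)$, so the values of $\lambda$ with $ke<2g$ have measure
$O(1/m)$. The total weight of $I_{k,u}$ is therefore at most
\[ k^2\Psi(u/k)-\tfrac12\kappa k\Phi(u/k)+O(k/m). \]
We multiply this by $\dim\cH_j$ and sum over $u$. The error terms add up to
$O(k^r)$.

For $f=\Psi$, formula (\ref{eq:EM}) still holds as an upper bound, with error
$o(k^{r-1})$. To see this, divide $\Delta$ into $k^2$ triangles by the three
families of lattice lines parallel to its sides. On each triangle $\sqrt\Psi$ lies
above its affine interpolant. So the average of $y^{r-2}\Psi$ over the vertices
exceeds its average over the triangle by at most $C(\eta+1/k)^2$, where $\eta$ is
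the oscillation of $\sqrt\Psi$ on the vertices. Now $\max\eta\to0$ by continuity,
and $\sum\eta=O(k)$ by concavity along each lattice line. Hence
$\sum(\eta+1/k)^2=o(k)$, as required. The lower order terms of $\dim\cH_j$ only
involve Riemann sums. We obtain
\[ w_k\leqslant\mu_0(\Psi)k^{n+1}
   +\tfrac12\big(\mu_1(\Psi)-\kappa\mu_0(\Phi)\big)k^n+o(k^n). \]
Thus $a_0=\mu_0(\Psi)$, we can compare the second coefficients, and by
(\ref{eq:fut})
\[ 2F(\cX)/c_0\geqslant\nu(-\Phi)+(\mu_1+\sigma\mu_0)(p\Phi-\Psi). \]
Both terms are non-negative. If $F(\cX)=0$, then $\Psi=p\Phi$, and $\Phi$ is an
affine function of $x$ by Lemma~\ref{lem:convex}. The weights of the invariant
filtration on $R'_{k,m}$ are then at most $k\Phi(m/k)$, so the last assertion
follows from property 3 in Proposition~\ref{prop:avg}.
\end{proof}

\section{The case of equality} \label{sec:eq}

Our goal is now the following description, in which no symmetry is assumed.

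\begin{prop}\label{prop:null}
Let $\cX$ be a normal test-configuration for $(X_v,L)$ with $F(\cX)=0$. Then there
are a basis $\ell_1,\dots,\ell_r$ of $V^*$ and rational numbers
$c,\eta_1,\dots,\eta_r$, such that the weight of $s=\sum f_a\ell^a\in R_k$, where
$f_a\in K$, is
\begin{equation}\label{eq:monomial}
 kc+\min\{\eta\cdot a\,|\,f_a\neq0\}.
\end{equation}
The filtration of $V^*$ which gives $\ell_j$ the weight $\eta_j$ comes from a
rational one-parameter subgroup of $CO(V)$, and $\ell_j(v)=0$ whenever $\eta_j>0$.
\end{prop}

Fix such an $\cX$, and take $\Phi$ from Proposition~\ref{prop:semi}. Using
(\ref{eq:EM}), (\ref{eq:fut}) and $\nu(\Phi)=0$, we find that the numbers
$\delta_{k,m}=k\Phi(m/k)\dim R'_{k,m}-w_{k,m}$ satisfy
\begin{equation}\label{eq:defect}
 \delta_{k,m}\geqslant0,\qquad\sum_m\delta_{k,m}=O(k^r).
\end{equation}
Let $\cG^\lambda\subset K\otimes U_k$ be the $K$-span of $\cF^\lambda R_k$. This
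filtration is finitely generated, so it defines a test-configuration for the
quadric over $K$. Write $a_0(\cG)$ for the leading coefficient of its total weight
$w_k(\cG)$. We estimate it by a log canonical argument in the spirit of
Berman~\cite{Be16}, using a divisor of basis type as in Fujita-Odaka~\cite{FO18}.

\begin{lem}\label{lem:generic}
We have $a_0(\cG)\leqslant\mu_0(\Phi)$.
\end{lem}

\begin{proof}
Choose a basis of $R'_{k,k}=H^0(B,kA)\otimes\Sym^kV^*$ adapted both to the induced
filtration and to the filtration by lexicographic leading monomials. Lift it to
$R_k$, preserving weights, and let $s\in\cF^\lambda R_l$ be the product of the
lifts, where $l=k\dim R'_{k,k}$ and $\lambda=w_{k,k}$. By (\ref{eq:defect}),
$\lambda/l\to\Phi(1)$ as $k\to\infty$.

The polynomial $s$ has degree $l$, and the leading term of its top degree part is
$f\cdot(z_1\cdots z_r)^{l/r}$ with $f\in H^0(B,lA)$. Homogenise $s$ using $z_0$. A
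diagonal one-parameter subgroup degenerates the divisor
$B\times Q+\frac rl\dv s$ on $B\times\PP^{r+1}$ to
\[ \{z_0z_{r+1}=0\}+\{z_1\cdots z_r=0\}+\tfrac rl\dv f . \]
Indeed, $s$ does not involve $z_{r+1}$, so the weight of that variable can be chosen
last. The limit has normal crossings, and its coefficients are at most $1$ because
$rp_0\leqslant1$. By openness of log canonicity and adjunction,
$(B\times Q,\frac rl\dv s)$ is log canonical. Its crepant pullback is $(X_v,S)$ with
\[ S=\tfrac rl\dv_{X_v}s-\Theta,\qquad\Theta=r\sum_j(1-j\epsilon)E_j, \]
where $s$ is now a section of $lL$. Moreover $K_{X_v}+S\sim_{\mathbf Q}\pi^*P$ for
$P\sim_{\mathbf Q}K_B+rA$. We take $P$ effective and supported at very general points.

For a divisor $Z$ on $X_v$, denote by $\overline Z$ the closure of $Z\times\C^*$ in
$\overline\cX$. The pair $(X_v\times\C,\,S\times\C+X_v\times\{0\})$ has non-negative
log discrepancies. So each component of $\cX_0$ has non-negative discrepancy for
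$(X_v\times\C,\,S\times\C)$, and $K_{\overline\cX/\PP^1}$ is equivalent to
$\overline{\pi^*P}-\overline S$ plus an effective divisor. Also $t^{-\lambda}s$ is a
section of $k\cL$ for $k=l$, vanishing to order $\lambda$ on the fibre at infinity.
It follows that
\begin{equation}\label{eq:ding}
 K_{\overline\cX/\PP^1}\cdot\cL^n\geqslant
 \overline{\pi^*P}\cdot\cL^n+\overline\Theta\cdot\cL^n
 -r\cL^{n+1}+r\frac\lambda lL^n .
\end{equation}
The restriction of $\cF^\lambda R_k$ to a very general fibre of $\pi$ has dimension
$\dim_K\cG^\lambda$, so the first term on the right is $n!\,(\kappa+rp_0)a_0(\cG)$.

For the second term take a small rational $\tau>0$, and define $p_\tau$ like $p$,
but with $j\epsilon+\tau r(1-j\epsilon)$ in place of $j\epsilon$ in $D(x)$, keeping
$A$ fixed. The top degree parts of sections of $k(L-\tau\Theta)$ lie in subspaces
$I\otimes U_{k,m}$ with $\dim I\leqslant kp_\tau(m/k)_++1$. By
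Proposition~\ref{prop:semi},
\[ \mathrm{vol}(\cL-\tau\overline\Theta)\leqslant(n+1)!\,\mu_0\big((p_\tau)_+\Phi\big), \]
with equality at $\tau=0$. Here we work with the strict transform of
$\overline\Theta$ on a resolution of $\overline\cX$. Since $\cL$ is big and nef
there, the left side has derivative $-(n+1)\overline\Theta\cdot\cL^n$ at $\tau=0$,
by Boucksom-Favre-Jonsson~\cite[Theorem A]{BFJ09}. Hence
$\overline\Theta\cdot\cL^n\geqslant n!\,\mu_0(\theta\Phi)$, where
\[ \theta=r\sum_jn_j(1-j\epsilon)\mathbf{1}_{\{x_j<j\epsilon\}}
        =r(p-p_0)-r(x-1)p' . \]
Divide (\ref{eq:ding}) by $n!$ and let $k\to\infty$. By (\ref{eq:inter}) and
(\ref{eq:fut}) we get
\[ \sigma\mu_0(p\Phi)\geqslant(\kappa+rp_0)a_0(\cG)
   +\mu_0\big(\theta\Phi-r(r+2)p\Phi+r\Phi(1)p\big). \]
By (\ref{eq:div}) the last term equals $-\mu_1(p\Phi)-rp_0\mu_0(\Phi)$. As
$\nu(\Phi)=0$, the lemma follows.
\end{proof}

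\begin{lem}\label{lem:affine}
Formula {\rm(\ref{eq:monomial})} holds for some affine coordinates $\ell_j$ on $V$
with coefficients in $K$. The induced filtration of linear parts comes from a
rational one-parameter subgroup of $CO(V)$ over $\overline K$.
\end{lem}

\begin{proof}
A $K$-subspace of $K\otimes U_{k,m}$ of dimension $i$ meets $R'_{k,m}$ in a space of
complex dimension at most $i\,h^0(D_{k,m})$, as one sees by projecting to $i$
coordinates. So if $w_{k,m}(\cG)$ is the total weight induced by $\cG$ on
$K\otimes U_{k,m}$, then
\begin{equation}\label{eq:rank}
 w_{k,m}\leqslant h^0(D_{k,m})\,w_{k,m}(\cG).
\end{equation}
We use this for $m\geqslant k^{1/3}$. With (\ref{eq:defect}) and the symmetry
$m\leftrightarrow2k-m$ of $\dim U_{k,m}$, it gives
\[ w_k(\cG)\geqslant k\Phi(1)\dim U_k-O(k^{1+r/3})-O(k^{r-1/3}). \]
The errors are $o(k^r)$. Comparing with Lemma~\ref{lem:generic}, we find that
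$a_0(\cG)=\mu_0(\Phi)$ and that the Futaki invariant of $\cG$ is non-positive. The
quadric is K\"ahler-Einstein, hence K-polystable~\cite{Be16}, and this remains true
over the field $\overline K\cong\C$. So the normalisation $\hat\cG$ of $\cG$ is a
product configuration over $\overline K$.

Any two parabolic subgroups of $SO(r+2)$ contain a common maximal torus. We can
therefore choose the one-parameter subgroup defining $\hat\cG$ to fix $\infty$. It
then acts on $V$ by affine similarities, and is diagonal in suitable affine
coordinates $\ell_j$, so $\hat\cG$ is given by (\ref{eq:monomial}). This formula
depends only on $c$ and on the filtration of the space of affine functions in which
$1,\ell_j$ have weights $0,\eta_j$. Since $\hat\cG$ is defined over $K$, so is this
filtration, and we can choose the $\ell_j$ over $K$.

Let $\bar\eta$ be the average of the $\eta_j$. The form $q$ has weight $2\bar\eta$,
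so the average weight of $\hat\cG$ on $K\otimes U_{k,m}$ is $kc+m\bar\eta$ for every
$m$. By (\ref{eq:rank}) and (\ref{eq:defect}) we have
$c+\bar\eta x\geqslant\Phi(x)$. Both sides have the same $\mu_0$-integral, so they
are equal.

Let $\hat\cF\supset\cF$ be the restriction of $\hat\cG$ to $R$. Applying
(\ref{eq:rank}) to $\hat\cF$ and $\hat\cG$, we see from (\ref{eq:defect}) that the
total weights of $\hat\cF$ and $\cF$ on $R_k$ differ by $O(k^{n-1})$. Both
filtrations have integer weights, so a common adapted basis shows that the kernel of
$\mathrm{gr}_\cF R\to\mathrm{gr}_{\hat\cF}R$ has dimension $O(k^{n-1})$ in degree
$k$. But $\cX$ is normal, so $\cX_0$ has pure dimension $n$ and no embedded
components, and every non-zero homogeneous ideal of its section ring grows like
$k^n$. The kernel is therefore zero, and $\cF=\hat\cF$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:null}]
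It remains to make the coordinates constant and linear. The filtration of affine
functions defines subbundles $\cE^\mu\subset\cE$. Put $d=\deg D$. The image of
$\cE^\mu$ in $\cO(D)\otimes V^*$ has rank $\#\{j\,|\,\eta_j\geqslant\mu\}$, and the
kernel is $\cO$ or $0$, so
\begin{equation}\label{eq:deg}
 \deg\cE^\mu\leqslant d\cdot\#\{1\leqslant j\leqslant r\,|\,\eta_j\geqslant\mu\}.
\end{equation}
We claim that equality holds for all $\mu$.

Order the monomials in $z$ by degree and then lexicographically. We can assume that
$\ell_j$ has leading monomial $z_j$. Let $m=\epsilon k$, and let
$\mathcal{S}^\lambda\subset\Sym^m\cE\otimes\cO(kM)$ be the subbundle generically
spanned by the $\ell^a$ with $\lambda_a:=kc+\eta\cdot a\geqslant\lambda$. Filtered by
leading monomials, it has one quotient $\cO(|a|D+kM-Z_a^\lambda)$ for each such $a$.
Here $Z^\lambda_a$ is effective, and it has degree $O(k)$ because the poles of
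$\ell^a$ do. Hence
\[ h^0(\mathcal{S}^\lambda)\leqslant\sum_{\lambda_a\geqslant\lambda}
   \big((d|a|-\deg Z^\lambda_a)_++1\big). \]
On the other hand $H^0(\mathcal{S}^\lambda)$ is the part of $\cF^\lambda R_k$ of
degree at most $m$, so (\ref{eq:defect}) gives
\[ \int_0^\infty h^0(\mathcal{S}^\lambda)\,d\lambda
   =\sum_{|a|\leqslant m}\lambda_a\,d|a|+O(k^{r+1}). \]
Thus $\sum_a\int_0^{\lambda_a}\min(\deg Z_a^\lambda,d|a|)\,d\lambda=O(k^{r+1})$.
Treating the terms with $|a|\leqslant\sqrt k$ separately, we conclude that
\begin{equation}\label{eq:small}
 \sum_a\int_0^{\lambda_a}\deg Z_a^\lambda\,d\lambda=o(k^{r+2}).
\end{equation}

We can also compute this sum exactly. Refine the $\cE^\mu$ to a complete flag, and
label its quotient line bundles by $j=0,\dots,r$ according to their weights, with
$\eta_0=0$. Write their degrees as $-b_0,d-b_1,\dots,d-b_r$, so that $\sum b_j=0$.
Computing $\deg\mathcal{S}^\lambda$ from this flag, the left side of
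(\ref{eq:small}) becomes
\[ \sum_{|a|\leqslant m}\lambda_a\Big((m-|a|)b_0+\sum_{j\geqslant1}a_jb_j\Big)
   =\binom{m+r+1}{r+2}\sum_j\eta_jb_j . \]
Therefore $\sum\eta_jb_j=0$. This number is the integral over $\mu$ of the
difference of the two sides of (\ref{eq:deg}), and the claim follows.

A subsheaf of degree zero in a trivial bundle is constant. So the image of $\cE^\mu$
is $\cO(D)\otimes V^*_\mu$ for a subspace $V_\mu^*\subset V^*$. If $\mu\leqslant0$,
then $\cE^\mu$ is generically spanned by $1$ and $V^*_\mu$. If $\mu>0$, then
$\cE^\mu(-D)$ is trivial. By (\ref{eq:ext}) it is spanned by $V_\mu^*$, and the
elements of $V^*_\mu$ vanish at $v$. Any basis adapted to the $V_\mu^*$ now has the
required properties.
\end{proof}

\section{Proof of the theorems} \label{sec:proof}

Take $X=X_{e_1}$ and $W=e_1^\perp$. The group $O(W)$ acts on $(X,L)$. Holomorphic
vector fields on $X_v$ come from vector fields on $Q$ vanishing at $0$, $v$ and
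$\infty$, so they form the Lie algebra of the stabiliser of $v$ in $CO(V)$. For $X$
this is $\mathfrak{so}(W)$.

The varieties $X_{\gamma(t)e_1}$, with $\gamma$ as in (\ref{eq:gamma}), form a smooth
family over $\C$ with central fibre $X_{v_+}$. By Lemma~\ref{lem:ample} this is a
test-configuration $\cX_\gamma$. Its central fibre is K-semistable by
Proposition~\ref{prop:semi}, so every $\C^*$-action on that fibre has zero Futaki
invariant. Thus $F(\cX_\gamma)=0$. The orbit of $v_+$ has smaller dimension than that
of $e_1$, so $X_{v_+}$ has more vector fields than $X$, and $\cX_\gamma$ is not a
product. Hence $X$ is not K-polystable. Symmetric test-configurations behave
differently.

\begin{lem}\label{lem:equiv}
Let $G\subset O(W)$ be reductive, with no non-zero fixed vector in $W$. In
Proposition~\ref{prop:null}, suppose that $v=e_1$ and that the filtration of $V^*$ is
$G$-invariant. Then, up to the shift $kc$, $\cF$ is given by the weights of a
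rational one-parameter subgroup of $SO(W)$ commuting with $G$.
\end{lem}

\begin{proof}
Every $G$-invariant subspace is compatible with the orthogonal splitting
$V^*=\C z_1\oplus W^*$. A filtration coming from $CO(V)$ is self-dual: the orthogonal
complement of $V^*_\mu$ consists of the vectors of weight greater than
$2\bar\eta-\mu$. It follows that $z_1$ has weight $\bar\eta$, and that the filtration
of $W^*$, shifted by $-\bar\eta$, is defined by a rational one-parameter subgroup
$\rho$ of $SO(W)$. We can choose $\rho$ to commute with $G$, since $G$ lies in a Levi
factor of the stabiliser of this filtration. As $z_1(e_1)\neq0$, we have
$\bar\eta\leqslant0$.

Suppose that $\bar\eta<0$. On each eigenspace of $\rho$ in $R_k$, the weight of a
section is then a constant plus $\bar\eta$ times its degree in $z$. So
$\mathrm{gr}_\cF R$ is isomorphic to the algebra of top degree parts of $R$. In this
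algebra the bidegree $(k,m_0+1)$ occurs for every $k$, while $(k,0)$ never occurs for
$k>0$ because $H^0(B,kM)=0$. Such an algebra is not finitely generated, which is a
contradiction. So $\bar\eta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}(a)]
Take a faithful representation of $G$ without trivial summands, and let $W$ be its
sum with its dual. Then $G\subset O(W)$ has no fixed vector. The filtration $\cF$
determines the filtration of $V^*$, so Lemma~\ref{lem:equiv} applies to every normal
$G$-equivariant test-configuration with $F=0$, and shows that it is a product. With
Proposition~\ref{prop:semi}, this means that $X$ is $G$-equivariantly K-polystable.
\end{proof}

For $r=3$ and $G=SO(2)$ this already proves the algebraic statements of
Theorem~\ref{thm:main} in dimension four. In higher dimensions we remove the extra
automorphisms by taking a quotient.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:groups}(b)]
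For $i\leqslant\min(3,r)$, let $\Gamma_i\cong(\mathbf{Z}/2)^{r-i}$ act on $V$ by
changing the signs of $z_{i+1},\dots,z_r$. Choose $B$ to be a connected \'etale
$\Gamma_1$-cover of a curve of genus at least $r$, take $N$ divisible by
$|\Gamma_1|$, and pull back the $D_j$ and $M$ from the quotient curve. Then
$\Gamma_i$ acts freely on $X$ by the diagonal action, and $L$ descends to
$Y_i=X/\Gamma_i$. Vector fields on $Y_i$ are the $\Gamma_i$-invariant elements of
$\mathfrak{so}(W)$. So the connected automorphism group $T_i$ of $Y_i$ is trivial for
$i=1,2$, and $T_3=SO(2)\cong\C^*$.

Let $\cY$ be a normal test-configuration for $Y_i$, and let $\cX$ be its
normalisation in $X\times\C^*$. For sufficiently divisible $d$, the finite map
$\cX^{(d)}\to\cY^{(d)}$ is unramified in codimension one, since both central fibres
are reduced. By (\ref{eq:inter}) and Proposition~\ref{prop:semi},
\[ dF(\cY)\geqslant F(\cY^{(d)})=|\Gamma_i|^{-2}F(\cX^{(d)})\geqslant0 . \]
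So $Y_i$ is K-semistable, and in particular its Futaki invariant vanishes.

Now let $i=1$ or $3$, and suppose that $\cY$ is $T_i$-equivariant with $F(\cY)=0$.
Proposition~\ref{prop:null} applies to $\cX^{(d)}$. Its coordinates $\ell_j$ are
constant along $B$, so the filtration of $V^*$ is invariant under the linear action
of $T_i\times\Gamma_i$. This group fixes no vector in $W$, and the identity component
of its centraliser in $SO(W)$ is $T_i$. By Lemma~\ref{lem:equiv}, the filtration of
$\cX^{(d)}$ is given, up to a shift, by a rational one-parameter subgroup of $T_i$.
Taking $\Gamma_i$-invariants, the same holds for $\cY^{(d)}$. As
$F(\cY^{(d)})=dF(\cY)$, the weights of $\cY$ are obtained by dividing by $d$, so
$\cY$ is a product. Therefore $Y_1$ is K-stable, and $Y_3$ is K-stable relative to
its maximal torus.

For $i=2$ or $3$ the subgroup $\gamma$ commutes with $\Gamma_i$, so
$\cX_\gamma/\Gamma_i$ is a test-configuration for $Y_i$ with smooth central fibre and
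zero Futaki invariant. The vector fields on its general and central fibres are given
by the stabilisers of $e_1$ and $v_+$ in $CO(\C^i)$. These have different dimensions,
so it is not a product. The double cover $Y_2\to Y_1$ thus proves
Theorem~\ref{thm:groups}(b). Finally, an extremal metric on $Y_3$ would have constant
scalar curvature, since the Futaki invariant vanishes. By
Berman-Darvas-Lu~\cite{BDL20} this would make $Y_3$ K-polystable, which it is not.
So $Y_3$ has all the properties in Theorem~\ref{thm:main}.
\end{proof}

\end{document}
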